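# Talagrand's inequality without independence: suprema of adapted empirical processes under weak moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Talagrand's inequality and its heavy-tailed versions control the deviations of the supremum of an empirical process through the variance of a single function. They require independent or weakly dependent observations. We prove upper deviation inequalities of the same form for arbitrarily dependent observations, centered at their conditional means, with only low moments for an envelope. Any bound for the expected supremum in terms of the conditional distributions can serve as the centering. The same method shows that in every Banach space the decoupling constants for tangent sequences satisfy $D_p\le CD_1$ for all $p\ge1$. This extends a theorem of Hitczenko and settles a problem left open by Cox and Veraar.

## 1. Introduction

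Much of the use of empirical processes in statistics rests on one principle: the size of a function class affects the expectation of the supremum, while the deviations above the expectation are essentially those of a single function. This paper asks whether the principle survives when both boundedness and independence are dropped.

We recall the bounded case first. Let $X_1,\dots,X_n$ be independent and identically distributed, and let $\mathcal F$ be a countable class of centered functions bounded by one. Put $Z=\sup_f|\sum_if(X_i)|$ and $\sigma^2=\sup_f\sum_i\operatorname{Var}f(X_i)$. Bousquet's form [3] of Talagrand's inequality [24] implies

$$
\mathbb P\Big(Z\ge(1+\varepsilon)\mathbb EZ+\sigma\sqrt{2x}+\Big(\frac1\varepsilon+\frac13\Big)x\Big)\le e^{-x}\qquad(x,\varepsilon>0).\tag{1}
$$

Klein and Rio [10] treat independent observations with different distributions.

Boundedness can be relaxed. Lederer and van de Geer [12], whose paper is our starting point, bound the moments of $(Z-(1+\varepsilon)\mathbb EZ)_+$ when an envelope has only $p$ moments. Related moment and Fuk–Nagaev inequalities are in [1, 2, 7, 8, 14].

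Less is known about dependence. Markov chains and mixing sequences are treated in [1, 21]. Without mixing, for instance when data are collected adaptively, one centers each term at its conditional mean and obtains a supremum of martingales. Chaining then gives tail bounds with an entropy integral in place of the expectation [26]. The inequalities for smooth Banach spaces [16, 17] and for matrices [25] have a deviation term that involves a strong variance, whose ratio to $\sigma^2$ can be of the order of the dimension. Closest in spirit to our work is that of Rakhlin and Sridharan [18], who turn bounds in expectation into tail bounds by means of regret inequalities. There, as in [20], the supremum is compared with one real martingale. The direct bound for the variance of that martingale has the supremum over $f$ *inside* the sum over $i$, which can cost a factor $n$.

We show that these losses can be avoided. Let the observations be arbitrary, let $Z$ and $\sigma$ be defined with conditional means and variances, and let $\mathcal E^*$ be the largest value of the envelope. Let $\Psi$ be any function of the conditional distributions that bounds the supremum in expectation. Theorem 3.1 gives, for $l\ge1$ and $0<\varepsilon\le1$,

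$$
\big\|(Z-(1+\varepsilon)\Psi)_+\big\|_l\le C\sqrt l\,\|\sigma\|_l+\frac{Cl}{\varepsilon}\|\mathcal E^*\|_l .
$$

Here $\|\cdot\|_l$ is the $L_l$ norm, and $C$ always denotes a universal constant. Theorem 3.2 is the corresponding version of (1), with similar constants. For independent observations one may take $\Psi=\mathbb EZ$.

Our second result dispenses with the envelope. Hitczenko [9] proved that the $L_p$ norm of a sum of adapted real variables is at most a constant times that of its conditionally independent copy, with a constant independent of $p$. Cox and Veraar [4] extended this to Hilbert spaces. To our knowledge, uniformity in $p$ has remained open for general Banach spaces with the decoupling property, including UMD spaces. Theorem 4.1 proves it for all of them.

Section 2 contains the definitions and examples. The main result is stated and discussed in Section 3, and the decoupling theorem in Section 4. The proofs are collected in Section 5.

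## 2. Adapted observations, envelopes and complexities

Let $\mathcal X$ be a Polish space and $\mathcal F$ a countable class of measurable real functions on it. An *adapted sequence* consists of a filtration $(\mathcal A_i)_{0\le i\le n}$ and $\mathcal A_i$-measurable variables $X_i$ with values in $\mathcal X$. We write $\mu_i$ for the conditional distribution of $X_i$ given $\mathcal A_{i-1}$ and require every $f\in\mathcal F$ to be $\mu_i$-integrable almost surely. Put

$$
Z_i(f):=f(X_i)-\mu_if,\qquad \|z\|_{\mathcal F}:=\sup_{f\in\mathcal F}|z(f)|,\qquad Z:=\Big\|\sum_{i=1}^nZ_i\Big\|_{\mathcal F}.
$$

Functions that depend on $i$ are covered by including $i$ in $X_i$. Martingales in a separable Banach space $E$ are covered by taking $\mathcal X=E$ and letting $\mathcal F$ be a countable norming subset of the dual unit ball.

The *weak variance* and the *envelope* are

$$
v_i(f):=\int(f-\mu_if)^2\,d\mu_i,\qquad \sigma^2:=\sup_{f\in\mathcal F}\sum_{i=1}^nv_i(f),\qquad \mathcal E_i:=\|Z_i\|_{\mathcal F},\qquad \mathcal E^*:=\max_{i\le n}\mathcal E_i .
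$$

All of these quantities may be random.

A *complexity* is a measurable function $\Psi$ of $n$ probability measures on $\mathcal X$, with values in $[0,\infty]$, such that

$$
\mathbb E\sup_{f\in\mathcal F}\Big|\sum_{i=1}^n\big(f(Y_i)-\nu_if\big)\Big|\le\mathbb E\,\Psi(\nu_1,\dots,\nu_n)\tag{2}
$$

for every adapted sequence $(Y_i)$, on any filtered probability space, with conditional distributions $(\nu_i)$. We abbreviate $\Psi(\mu_1,\dots,\mu_n)$ by $\Psi$ and assume that it is almost surely finite. The main examples are the following.

**(a) Statistical models.** Let $\mathcal M$ be a Borel set of $n$-tuples of distributions. Let $R(\mathcal M)$ be the supremum of $\mathbb EZ$ over all adapted sequences with $(\mu_1,\dots,\mu_n)\in\mathcal M$ almost surely. The function equal to $R(\mathcal M)$ on $\mathcal M$ and to $\infty$ elsewhere is a complexity. If $\mathcal F$ is uniformly bounded and $\mathcal M$ is unrestricted, then $R(\mathcal M)$ is at most twice the unnormalized sequential Rademacher complexity of $\mathcal F\cup-\mathcal F$ [19].

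**(b) Independence.** If $\mathcal M$ is a single point, the observations are independent and $R(\mathcal M)=\mathbb EZ$.

**(c) Martingale type 2.** Suppose that $\mathbb E\|\sum_id_i\|^2\le D^2\sum_i\mathbb E\|d_i\|^2$ for all martingale differences in $E$. This holds in the $(2,D)$-smooth spaces of [17]. Then $\Psi=3DV$ is a complexity, where $V^2:=\sum_i\mathbb E[\mathcal E_i^2\mid\mathcal A_{i-1}]$. Indeed, stopping just before the partial sums of $V^2$ exceed $t^2/D^2$ gives

$$
\mathbb P(Z>t)\le\mathbb P(DV>t)+t^{-2}\,\mathbb E\min(D^2V^2,t^2),
$$

and it remains to integrate over $t$.

**(d) Matrices.** Consider symmetric $d\times d$ martingale differences with $\|X_i\|\le K$ and $\|\sum_i\mathbb E[X_i^2\mid\mathcal A_{i-1}]\|\le v^2$, in the operator norm. The matrix Freedman inequality [25] gives $R(\mathcal M)\le C(v\sqrt{\log(2d)}+K\log(2d))$ for this model.

## 3. Main result

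The following theorem makes no assumption on the dependence between the observations.

**Theorem 3.1.** *Let $\Psi$ be a complexity. For all $l\ge1$ and $\varepsilon>0$,*

$$
\big\|(Z-(1+\varepsilon)\Psi)_+\big\|_l\le3^{1/l}\left[2\sqrt{(1+\varepsilon)(l+1)}\,\|\sigma\|_l+\Big(1+\frac{2(l+1)}{\log(1+\varepsilon)}\Big)\|\mathcal E^*\|_l\right].
$$

Under the assumption $\mathbb E\mathcal E_i^p\le M^p$ of [12], we have $\|\mathcal E^*\|_l\le n^{1/p}M$ for $l\le p$. For $p>2$, the envelope term is thus of lower order than a variance term of size $\sqrt n$. The theorem therefore matches, for arbitrary dependence, the orders known for independent observations [2, 8].

There is also an exponential form.

**Theorem 3.2.** *Let $\Psi$ be a complexity and $s,K,L\ge0$. Let $G$ be the event that $\sigma\le s$ and*

$$
\Big\|\sum_{i\in I}Z_i\Big\|_{\mathcal F}\le L+K|I|\qquad\text{for all }I\subset\{1,\dots,n\}.
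$$

*Then, for all $x,\varepsilon>0$,*

$$
\mathbb P\left(G\cap\Big\{Z>(1+\varepsilon)\Psi+s\sqrt{2(1+\varepsilon)x}+L+\frac{2Kx}{\log(1+\varepsilon)}\Big\}\right)\le e^{-x}.
$$

For $\mathcal E^*\le K$ and $L=0$, this is the martingale version of (1). The coefficient of $s\sqrt x$ tends to the Gaussian value $\sqrt2$ as $\varepsilon\to0$. The parameter $L$ helps when the envelope is large but different observations attain it at different functions, since $L$ is not multiplied by $x$. In example (d), the theorem replaces the deviation term $v\sqrt x$ of [25] by $s\sqrt x$, where $s^2$ only has to bound $\sup_{|u|=1}\sum_i\mathbb E[\langle u,X_iu\rangle^2\mid\mathcal A_{i-1}]$.

Two consequences follow. The first is a Fuk–Nagaev inequality.

**Corollary 3.1.** *Suppose that $\sigma\le s$ almost surely and that $\mathbb E\mathcal E_i^p\le M^p$ for all $i$ and some $p\ge1$. For $\varepsilon>0$ and $0<\delta<1$, with probability at least $1-\delta$,*

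$$
Z\le(1+\varepsilon)\Psi+s\sqrt{2(1+\varepsilon)\log(2/\delta)}+\Big(1+\frac{2(p+1)}{\log(1+\varepsilon)}\Big)M\Big(\frac{2n}\delta\Big)^{1/p}.
$$

The second is Theorem 3.1 with $\varepsilon=1$ and the complexity of example (c).

**Corollary 3.2.** *In a space of martingale type 2 with constant $D$, for all $l\ge1$,*

$$
\|Z\|_l\le6D\|V\|_l+C\sqrt l\,\|\sigma\|_l+Cl\,\|\mathcal E^*\|_l .
$$

In Pinelis's inequality [17], the factor $\sqrt l$ multiplies $D\|V\|_l$. For conditionally isotropic increments in Euclidean $\mathbb R^d$, that term has order $\sqrt{ndl}$, whereas our first two terms have order $\sqrt{nd}+\sqrt{nl}$. Corollary 3.1 improves the Gaussian term of [16] in the same way.

**Remark 3.1.** Under dependence, $\Psi$ cannot be replaced by $\mathbb EZ$. In $\ell_1^n$, take $X_i=\xi\epsilon_ie_i/n$. Here $e_i$ are the unit vectors, $\xi$ is an $\mathcal A_0$-measurable Bernoulli variable with mean $\alpha<1/(1+\varepsilon)$, and the $\epsilon_i$ are independent random signs. Then $Z=\xi$ for every $n$, while $\sigma\le n^{-1/2}$ and $\mathcal E^*\le1/n$.

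On the other hand, a constant centering that is valid throughout a model $\mathcal M$ must be at least $R(\mathcal M)$, up to the deviation terms, as the case $l=1$ shows. In this sense the centering of example (a) is optimal up to the factor $1+\varepsilon$. Our results concern upper deviations only.

## 4. Complementary bounds

For many norms, the dependent sum can be compared directly with an independent one.

Let $d_1,\dots,d_n$ be adapted, with values in a separable Banach space $E\neq\{0\}$ and conditional distributions $\mu_i$. The *decoupled tangent sequence* $(d_i')$ consists of the coordinates of $E^n$ on the space $\Omega\times E^n$ with measure $\mathbb P(d\omega)\bigotimes_i\mu_i(\omega,dy_i)$; see [11]. Thus the $d_i'$ are independent given $\omega$. We write $\mathbb E'$ for expectation given $\omega$, and put $S=\sum_id_i$ and $S'=\sum_id_i'$. Let $D_p(E)\in[1,\infty]$ be the least constant such that

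$$
\|S\|_p\le D_p(E)\,\|S'\|_p
$$

for all finite adapted sequences in $L_p(E)$. Finiteness of $D_p(E)$ does not depend on $p$, and it holds for UMD spaces and for $L_1$; see [4].

**Theorem 4.1.** *For every separable Banach space $E$ and all $1\le p<\infty$,*

$$
D_p(E)\le10^4\,D_1(E).
$$

Hence, if $D_1(E)<\infty$, every upper moment bound for independent sums in $E$ transfers to adapted sums with the same growth in $p$. One applies the bound to $S'$ given $\omega$. Gaussian concentration, for instance, gives $(\mathbb E'\|S'\|^p)^{1/p}\le\mathbb E'\|S'\|+C\sqrt p\,\sigma$ when the $\mu_i$ are centered Gaussian. Since then also $\sigma\le\sqrt{\pi/2}\,\mathbb E'\|S'\|$, we obtain the following.

**Corollary 4.1.** *Suppose that the $\mu_i$ are centered Gaussian, and let $\gamma:=\mathbb E'\|S'\|$. Then, for all $p\ge1$,*

$$
\|S\|_p\le CD_1(E)\big(\|\gamma\|_p+\sqrt p\,\|\sigma\|_p\big),\qquad\text{and in particular}\qquad\|S\|_p\le CD_1(E)\sqrt p\,\|\gamma\|_p .
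$$

Applied to stochastic integrals of adapted step processes, this gives the upper Burkholder–Davis–Gundy inequality with the optimal order $\sqrt p$ in every UMD space. For 2-smooth spaces, and with the strong variance on the right, that order was obtained by Seidler [23].

## 5. Proofs

### 5.1. Proofs of Theorems 3.1 and 3.2

We condition on the event that $Z$ is large, which changes the conditional distributions at a total entropy cost that is easy to bound. We then resample each observation so that its original conditional distribution is restored, and apply (2) to the resampled sequence. Conditioning and stepwise coupling are the ingredients of Marton's transportation method [15], developed further by Dembo [6] and Samson [21, 22]. Here the resampled sequence follows the conditional distributions generated by the conditioned path, so no mixing is needed.

Throughout, $\kappa:=1+\varepsilon$. We begin with the coupling for one step.

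**Lemma 5.1.** *Let $\mu$ and $q\mu$ be probability measures, and let $H=\int q\log q\,d\mu$. There are a Markov kernel $T$ and a function $w$ with values in $[0,1]$ such that*

$$
(q\mu)T=\mu,\qquad\int wq\,d\mu\le\frac{2H}{\log\kappa},
$$

*and such that, for all $x$ and all $g\in L_2(\mu)$ with $\mu g=0$,*

$$
\big|g(x)-\kappa Tg(x)-w(x)g(x)\big|\le\sqrt{2\kappa H\,\mu(g^2)} .
$$

*Proof.* Put

$$
a:=\min(1,\kappa/q),\qquad\tilde q:=aq=\min(q,\kappa),\qquad\eta:=1-\int\tilde q\,d\mu=\int(q-\kappa)_+\,d\mu,
$$

where $a=1$ if $q=0$. Define

$$
T(x,dy):=\frac{a(x)\,\delta_x(dy)+\big(1-a(x)+\kappa-\tilde q(y)\big)\mu(dy)}{\kappa+\eta}.
$$

The numerator is a nonnegative measure of mass $\kappa+\eta$. Its integral against $q(x)\mu(dx)$ has $\mu$-density $\tilde q+\eta+\kappa-\tilde q=\kappa+\eta$. Hence $T$ is a Markov kernel and $(q\mu)T=\mu$.

Let $\theta:=\kappa/(\kappa+\eta)$ and $w:=1-\theta a$. If $\mu g=0$, then

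$$
g(x)-\kappa Tg(x)-w(x)g(x)=\theta\int g\,(\tilde q-1)\,d\mu.\tag{3}
$$

Moreover,

$$
\int wq\,d\mu=1-\theta(1-\eta)=\frac{(1+\kappa)\eta}{\kappa+\eta}\le2\eta .
$$

We have $H=\int h(q)\,d\mu$ with $h(u)=u\log u-u+1$. Since $h'\ge\log\kappa$ on $[\kappa,\infty)$ and $h''\ge1/\kappa$ on $(0,\kappa]$,

$$
h(u)\ge(u-\kappa)_+\log\kappa,\qquad h(u)\ge\frac{(\min(u,\kappa)-1)^2}{2\kappa}.
$$

The first inequality gives $\eta\le H/\log\kappa$. The second gives $\int(\tilde q-1)^2d\mu\le2\kappa H$, and the Cauchy–Schwarz inequality in (3) completes the proof. ∎

Next we set up the conditioning. For an event $B$ of positive probability, let

$$
\mathbb Q:=\mathbb P(\,\cdot\mid B),\qquad\pi_i:=\mathbb P(B\mid\mathcal A_i),\qquad\ell_i:=-\log\pi_i .
$$

The $\ell_i$ are nonnegative and $\mathbb Q$-integrable, because $-u\log u$ is bounded on $[0,1]$. On $\{\pi_{i-1}>0\}$, write

$$
\mathbb E[\pi_i/\pi_{i-1}\mid\mathcal A_{i-1},X_i]=q_i(X_i),
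$$

where $q_i=q_i(\omega,x)\ge0$ is measurable for the product of $\mathcal A_{i-1}$ and the Borel sets. Then $\mu_iq_i=1$ almost surely on this set. Wherever this fails, or $\pi_{i-1}=0$, put $q_i\equiv1$.

By Bayes' rule, $q_i\mu_i$ is the conditional distribution of $X_i$ given $\mathcal A_{i-1}$ under $\mathbb Q$. Jensen's inequality gives, $\mathbb Q$-almost surely,

$$
H_i:=\int q_i\log q_i\,d\mu_i\le\mathbb E\Big[\frac{\pi_i}{\pi_{i-1}}\log\frac{\pi_i}{\pi_{i-1}}\Bigm|\mathcal A_{i-1}\Big]=\mathbb E_{\mathbb Q}[\ell_{i-1}-\ell_i\mid\mathcal A_{i-1}].\tag{4}
$$

Summing, and using Jensen's inequality again,

$$
\mathbb E_{\mathbb Q}\sum_iH_i\le\mathbb E_{\mathbb Q}\ell_0\le\log\mathbb E_{\mathbb Q}\frac1{\pi_0}\le\log\frac1{\mathbb P(B)}.\tag{5}
$$

Random variances and envelopes require a weighted form of (5). For a nonnegative random variable $A$ and $0<\beta<1$, put

$$
A^\downarrow(\beta):=\inf\{a\ge0:\mathbb P(A>a)\le\beta\},\qquad A^\sharp(\beta):=A^\downarrow(\beta)+\int_\beta^1A^\downarrow(u)\frac{du}u .
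$$

The function $A^\downarrow$ has the distribution of $A$ under Lebesgue measure. Together with Hardy's inequality, this gives, for $l\ge1$,

$$
\|A^\downarrow\|_{L_l(0,1)}=\|A\|_l,\qquad\|A^\sharp\|_{L_l(0,1)}\le(l+1)\|A\|_l.\tag{6}
$$

**Lemma 5.2.** *Let $0\le A_1\le\dots\le A_n\le A<\infty$, where $A_i$ is $\mathcal A_{i-1}$-measurable. Suppose that $\mathbb P(B)\ge\beta$ and that $A\le A^\downarrow(\beta)$ on $B$. Then*

$$
\mathbb E_{\mathbb Q}\sum_iA_iH_i\le A^\sharp(\beta).
$$

*Proof.* The left-hand side equals

$$
\int_0^{A^\downarrow(\beta)}J(a)\,da,\qquad J(a):=\mathbb E_{\mathbb Q}\sum_i1_{\{A_i>a\}}H_i .
$$

Fix $a<A^\downarrow(\beta)$, so that $y:=\mathbb P(A>a)>\beta$. Let $\tau$ be the first $i$ with $A_i>a$, or $\infty$ if there is none. Since $\{\tau\le i\}\in\mathcal A_{i-1}$, inequality (4) telescopes to

$$
J(a)\le\mathbb E_{\mathbb Q}[\ell_{\tau-1};\,\tau\le n].
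$$

Furthermore,

$$
\mathbb E_{\mathbb Q}[e^{\ell_{\tau-1}};\,\tau\le n]=\frac1{\mathbb P(B)}\sum_i\mathbb E\Big[\frac{1_B}{\pi_{i-1}};\,\tau=i,\ \pi_{i-1}>0\Big]\le\frac y\beta .
$$

The inequality $\ell\le\log(y/\beta)+(\beta/y)e^\ell$ now yields $J(a)\le\log(y/\beta)+1$. Finally, by Fubini's theorem,

$$
\int_0^{A^\downarrow(\beta)}\log\frac{\mathbb P(A>a)}\beta\,da=\int_\beta^1A^\downarrow(u)\frac{du}u .\qquad∎
$$

The next lemma is the only place where the complexity is used.

**Lemma 5.3.** *Suppose that $\Psi$ and $\sigma$ are bounded on $B$. There are $\mathcal A_i$-measurable variables $w_i\in[0,1]$ with $\mathbb E_{\mathbb Q}[w_i\mid\mathcal A_{i-1}]\le2H_i/\log\kappa$ such that*

$$
\mathbb E_{\mathbb Q}[Z-\kappa\Psi]\le\sqrt{2\kappa}\;\mathbb E_{\mathbb Q}\sup_f\sum_i\sqrt{v_i(f)H_i}+\mathbb E_{\mathbb Q}\Big\|\sum_iw_iZ_i\Big\|_{\mathcal F}.\tag{7}
$$

*Proof.* Apply Lemma 5.1 to $\mu_i$ and $q_i$. Call the kernel $T_i$, and let $w_i$ be the value of the function $w$ at $X_i$. The explicit formulas show that the kernel and the function depend on $\omega$ in an $\mathcal A_{i-1}$-measurable way. The bound on the conditional mean of $w_i$ is part of Lemma 5.1.

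On $\Omega\times\mathcal X^n$, consider the measure

$$
\widetilde{\mathbb Q}(d\omega,dy):=\mathbb Q(d\omega)\bigotimes_{i=1}^nT_i(X_i(\omega),dy_i).
$$

Let $Y_i$ be the new coordinates, and let $\mathcal G_i$ be generated by $\mathcal A_i$ and $Y_1,\dots,Y_i$. We claim that $Y_i$ has conditional distribution $\mu_i$ given $\mathcal G_{i-1}$.

Let $U$ be bounded and $\mathcal G_{i-1}$-measurable, and let $\bar U$ be its mean given $\omega$. Then $\bar U$ is $\mathcal A_{i-1}$-measurable, because the measures $T_k(X_k,\cdot)$ with $k<i$ are. For bounded measurable $\varphi$,

$$
\mathbb E_{\widetilde{\mathbb Q}}[U\varphi(Y_i)]=\mathbb E_{\mathbb Q}[\bar U\,T_i\varphi(X_i)]=\mathbb E_{\mathbb Q}\Big[\bar U\int T_i\varphi\;q_i\,d\mu_i\Big]=\mathbb E_{\widetilde{\mathbb Q}}[U\,\mu_i\varphi].
$$

This proves the claim. Jensen's inequality given $\omega$, followed by (2), shows that

$$
\mathbb E_{\mathbb Q}\sup_f\Big|\sum_i\big(T_if(X_i)-\mu_if\big)\Big|\le\mathbb E_{\widetilde{\mathbb Q}}\sup_f\Big|\sum_i\big(f(Y_i)-\mu_if\big)\Big|\le\mathbb E_{\mathbb Q}\Psi.\tag{8}
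$$

Lemma 5.1 with $g=f-\mu_if$ gives

$$
\big|Z_i(f)-\kappa\big(T_if(X_i)-\mu_if\big)-w_iZ_i(f)\big|\le\sqrt{2\kappa\,v_i(f)H_i}.
$$

Sum over $i$, take the supremum over $f$, integrate, and use (8). ∎

*Proof of Theorem 3.2.* Suppose that the event in the theorem has probability greater than $e^{-x}$. Let $B$ be its intersection with $\{\Psi\le m\}$, where $m$ is so large that still $\mathbb P(B)>e^{-x}$.

By the Cauchy–Schwarz inequality and (5),

$$
\mathbb E_{\mathbb Q}\sup_f\sum_i\sqrt{v_i(f)H_i}\le s\,\mathbb E_{\mathbb Q}\Big(\sum_iH_i\Big)^{1/2}\le s\sqrt{\log(1/\mathbb P(B))}.\tag{9}
$$

Writing $w_i=\int_0^11_{\{w_i>u\}}du$, we see that $\|\sum_iw_iZ_i\|_{\mathcal F}\le L+K\sum_iw_i$ on $G$. By (5), $\mathbb E_{\mathbb Q}\sum_iw_i\le2x/\log\kappa$. Hence (7) gives

$$
\mathbb E_{\mathbb Q}[Z-\kappa\Psi]\le s\sqrt{2\kappa x}+L+\frac{2Kx}{\log\kappa}.
$$

This is impossible, since $Z-\kappa\Psi$ exceeds the right-hand side everywhere on $B$. ∎

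*Proof of Theorem 3.1.* We may assume that the right-hand side is finite. Write $W:=(Z-\kappa\Psi)_+$ and $F:=\mathcal E^*$. Fix $0<\beta<1/3$ and $0\le t<W^\downarrow(3\beta)$. Then $\mathbb P(W>t)>3\beta$, so for large $m$ the event

$$
B:=\{W>t,\ \sigma\le\sigma^\downarrow(\beta),\ F\le F^\downarrow(\beta),\ \Psi\le m\}
$$

has probability greater than $\beta$. The left-hand side of (7) is at least $t$. We bound the two terms on its right.

For the first term, let $\sigma_i^2:=\sup_f\sum_{k\le i}v_k(f)$. These variables are nondecreasing in $i$ and $\mathcal A_{i-1}$-measurable. With the convention $0/0=0$,

$$
\sum_i\frac{v_i(f)}{\sigma_i}\le\sum_i\frac{v_i(f)}{(\sum_{k\le i}v_k(f))^{1/2}}\le2\sigma .
$$

The Cauchy–Schwarz inequality and Lemma 5.2 therefore give

$$
\mathbb E_{\mathbb Q}\sup_f\sum_i\sqrt{v_i(f)H_i}\le\mathbb E_{\mathbb Q}\Big(2\sigma\sum_i\sigma_iH_i\Big)^{1/2}\le\sqrt{2\,\sigma^\downarrow(\beta)\,\sigma^\sharp(\beta)} .
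$$

For the second term, let $A_i:=\max_{k<i}\mathcal E_k$, with $A_1=0$. Then $w_i\mathcal E_i\le w_iA_i+(\mathcal E_i-A_i)_+$ and $\sum_i(\mathcal E_i-A_i)_+=F$. By Lemma 5.2,

$$
\mathbb E_{\mathbb Q}\Big\|\sum_iw_iZ_i\Big\|_{\mathcal F}\le F^\downarrow(\beta)+\frac2{\log\kappa}\mathbb E_{\mathbb Q}\sum_iA_iH_i\le F^\downarrow(\beta)+\frac{2F^\sharp(\beta)}{\log\kappa}.\tag{10}
$$

Letting $t$ increase to $W^\downarrow(3\beta)$, we obtain

$$
W^\downarrow(3\beta)\le2\sqrt{\kappa\,\sigma^\downarrow(\beta)\,\sigma^\sharp(\beta)}+F^\downarrow(\beta)+\frac{2F^\sharp(\beta)}{\log\kappa}.
$$

This holds trivially if $W^\downarrow(3\beta)=0$. Now take norms in $L_l(0,1/3)$. The left-hand side has norm $3^{-1/l}\|W\|_l$. By (6) and the Cauchy–Schwarz inequality, the right-hand side has norm at most

$$
2\sqrt{\kappa(l+1)}\,\|\sigma\|_l+\Big(1+\frac{2(l+1)}{\log\kappa}\Big)\|F\|_l .\qquad∎
$$

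*Proof of Corollary 3.1.* Let $F=\mathcal E^*$ and $\beta=\delta/2$. Markov's inequality gives $F^\downarrow(u)\le M(n/u)^{1/p}$, and hence $F^\sharp(\beta)\le(p+1)M(n/\beta)^{1/p}$.

Suppose that the asserted bound fails with probability greater than $\delta$. Intersect the event of failure with $\{F\le F^\downarrow(\beta),\ \sigma\le s,\ \Psi\le m\}$ to obtain an event $B$ with $\mathbb P(B)>\beta$. Inserting (9) and (10) into (7) contradicts the definition of $B$. ∎

### 5.2. Proof of Theorem 4.1

We condition on a large deviation again, and now apply the $L_1$ decoupling inequality under $\mathbb Q$. The resulting independent variables have distributions $q_i\mu_i$. The following lemma compares them with the original ones. Its proof uses the stopping argument behind the Hoffmann-Jørgensen inequality; see [13, Chapter 6].

**Lemma 5.4.** *Let $\xi_1,\dots,\xi_m$ be independent centered random vectors in $E$ with $\|\sum_i\xi_i\|_p\le r$, where $p\ge1$ and $r>0$. Let $\nu$ be a probability measure on $E^m$ with relative entropy $H$ with respect to their joint distribution. Then*

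$$
\int\Big\|\sum_iy_i1_{\{\|y_i\|\le16r\}}\Big\|\,\nu(dy)\le32r\Big(1+\frac Hp\Big).
$$

*Proof.* Write $\bar y_i:=y_i1_{\{\|y_i\|\le16r\}}$. Let $\tau_0=0$, and let $\tau_{k+1}$ be the first $j$ with $\tau_k<j\le m$ and $\|\sum_{\tau_k<i\le j}\bar y_i\|>16r$. Let $N(y)$ be the number of indices $k\ge1$ for which $\tau_k$ exists. Each completed piece of the sum has norm at most $32r$, so

$$
\Big\|\sum_i\bar y_i\Big\|\le32r\,N(y)+16r.\tag{11}
$$

By Doob's inequality, with probability at least $1-8^{-p}$ all partial sums of the $\xi_i$ have norm at most $8r$. On this event no term is truncated, and every sum over an interval has norm at most $16r$. Independence, applied at the successive stopping times, gives $\mathbb P(N(\xi)\ge k)\le8^{-kp}$. Therefore

$$
\mathbb Ee^{pN(\xi)}\le\sum_{k\ge0}(e/8)^{kp}\le\frac1{1-e/8}\le e^{1/2}.
$$

The variational inequality for relative entropy yields $p\int N\,d\nu\le H+1/2$. Insert this into (11). ∎

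*Proof of Theorem 4.1.* Assume that $D_1:=D_1(E)$ is finite. We first treat martingale differences $d_i\in L_p(E)$.

*Step 1: a predictable scale.* Put

$$
N_i:=\Big(\mathbb E'\Big\|\sum_{k\le i}d_k'\Big\|^p\Big)^{1/p},\qquad d^*:=\max_i\|d_i\|,\qquad d'^*:=\max_i\|d_i'\|,
$$

$$
A_i:=\max\Big(N_i,\max_{k<i}\|d_k\|\Big),\qquad A:=\max(N_n,d^*).
$$

The $N_i$ are nondecreasing by Jensen's inequality. Hence the $A_i$ are nondecreasing, $\mathcal A_{i-1}$-measurable and bounded by $A$.

For $t>0$,

$$
\mathbb P(d^*>t)\le\mathbb P(d'^*>t)+\sum_i\mathbb P\Big(\|d_i\|>t,\ \max_{k<i}\|d_k'\|\le t\Big)=2\,\mathbb P(d'^*>t).
$$

The equality holds because $d_i$ and $d_i'$ have the same distribution given $\mathcal A_{i-1}$ and $d_1',\dots,d_{i-1}'$; this argument is standard [11]. Symmetrization and Lévy's inequality [13, Proposition 2.3], applied given $\omega$, show that $\|d'^*\|_p\le2^{1+1/p}\|S'\|_p$. Since $\|N_n\|_p=\|S'\|_p$, we conclude that

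$$
\|A\|_p\le9\|S'\|_p.\tag{12}
$$

*Step 2: truncation.* Let $r_i$ be the smallest number $2^k$, $k\in\mathbb Z$, that is at least $A_i$, with $r_i=0$ if $A_i=0$. Then $A_i\le r_i\le2A_i$. In the manner of Davis's decomposition [5], put

$$
\bar d_i:=d_i1_{\{\|d_i\|\le16r_i\}} .
$$

The norm of a discarded increment is more than 16 times that of every earlier increment. The discarded norms thus sum to at most $16d^*/15$, and

$$
\|S\|\le2A+\Big\|\sum_i\bar d_i\Big\|.\tag{13}
$$

*Step 3: decoupling under $\mathbb Q$.* Write $W:=\|S\|$. Fix $0<\beta<1/2$ and $0\le t<W^\downarrow(2\beta)$. The event

$$
B:=\{W>t,\ A\le A^\downarrow(\beta)\}
$$

has probability greater than $\beta$. Define $\mathbb Q$, $q_i$ and $H_i$ as in Section 5.1, with $X_i=d_i$.

Under $\mathbb Q$, the sequence $(\bar d_i)$ is adapted and bounded. Since $r_i$ is $\mathcal A_{i-1}$-measurable, the conditional distribution of $\bar d_i$ is the image of $q_i\mu_i$ under the truncation. The definition of $D_1$, applied on the probability space with measure $\mathbb Q$, gives

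$$
\mathbb E_{\mathbb Q}\Big\|\sum_i\bar d_i\Big\|\le D_1\,\mathbb E_{\mathbb Q}\int\Big\|\sum_iy_i1_{\{\|y_i\|\le16r_i\}}\Big\|\bigotimes_i(q_i\mu_i)(dy_i).\tag{14}
$$

Fix $\omega$ and group the indices into the sets $I_r:=\{i:r_i=r\}$. Indices with $r_i=0$ contribute nothing. If $r>0$ and $j$ is the last element of $I_r$, Jensen's inequality gives

$$
\Big(\mathbb E'\Big\|\sum_{i\in I_r}d_i'\Big\|^p\Big)^{1/p}\le N_j\le r .
$$

The relative entropy of $\bigotimes_{i\in I_r}q_i\mu_i$ with respect to $\bigotimes_{i\in I_r}\mu_i$ is $\sum_{i\in I_r}H_i$. The distinct values of $r$ sum to at most $4A$. By Lemma 5.4, the integral in (14) is at most

$$
\sum_{r:\,I_r\ne\emptyset}32r\Big(1+\frac1p\sum_{i\in I_r}H_i\Big)\le128A+\frac{64}p\sum_iA_iH_i .
$$

Now $t\le\mathbb E_{\mathbb Q}W$. We combine (13), (14) and Lemma 5.2, and let $t$ increase to $W^\downarrow(2\beta)$. This gives

$$
W^\downarrow(2\beta)\le(2+128D_1)\,A^\downarrow(\beta)+\frac{64D_1}p\,A^\sharp(\beta).
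$$

Take norms in $L_p(0,1/2)$. The factor $1/p$ compensates for the factor $p+1\le2p$ in (6). With (12) and $D_1\ge1$, we get

$$
\|S\|_p\le2^{1/p}\cdot258D_1\|A\|_p\le4644\,D_1\|S'\|_p.\tag{15}
$$

*Step 4: general adapted sequences.* Let $m_i:=\mathbb E[d_i\mid\mathcal A_{i-1}]$. Then $\sum_im_i=\mathbb E'S'$, so $\|\sum_im_i\|_p\le\|S'\|_p$. The martingale differences $d_i-m_i$ have the decoupled tangent sequence $d_i'-m_i$, whose sum has $L_p$ norm at most $2\|S'\|_p$. By (15),

$$
\|S\|_p\le(1+9288\,D_1)\|S'\|_p\le10^4D_1\|S'\|_p .\qquad∎
$$
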